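\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{open}[theorem]{Open question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Tb}{\overline{T}}

\begin{document}

\title[Light rays in the Lorentz mirror model]{Light rays in the Lorentz mirror model are polynomially sub-ballistic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a light ray moving on $\Z^d$ among independent random mirrors of density $p$.
For every $d\geq2$ and every $p>0$, we prove that the ray crosses a slab of width $R$ with probability at most $C(pR)^{-a}$, and that its mean square displacement at time $t$ is at most $Ct^2(pt)^{-a}$, where $a>0$ and $C$ depend only on $d$.
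In particular, every infinite ray has mass dimension at least $1+a$.
The optimal value of $a$ is not determined.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study the deterministic motion of a particle among random scatterers placed on $\Z^d$, with $d\geq2$.
Let $\mathcal D=\{\pm e_1,\ldots,\pm e_d\}$ be the set of velocities.
A \emph{scatterer} is a permutation $\pi$ of $\mathcal D$ such that $\pi(u)\neq-u$ for all $u$: a particle which enters with velocity $u$ leaves with velocity $\pi(u)$.
It is a \emph{mirror} if the motion can be retraced, that is, if $\pi(-\pi(u))=-u$ for all $u$.
The environment is a family $(\pi_x)_{x\in\Z^d}$ of independent scatterers with a common law $\mu$, on which we make two assumptions:
\begin{itemize}
\item the law $\mu$ is invariant under conjugation by the symmetries of the lattice (signed permutations of the coordinates);
\item the \emph{density} $p=\mu(\pi(e_1)\neq e_1)$ is positive.
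\end{itemize}
Thus $\pi(u)=u$ with probability $1-p$, and $\pi(u)$ equals each of the $2d-2$ velocities orthogonal to $u$ with probability $p/(2d-2)$.
In the classical planar case, each vertex carries one of the two diagonal mirrors with probability $p/2$ each, and is empty otherwise.

Starting from $X_0=0$ and an incoming velocity $V_0$, the \emph{ray} is defined by
\[V_{t+1}=\pi_{X_t}(V_t)\quad\text{and}\quad X_{t+1}=X_t+V_{t+1}.\]
We write $\PP_u$ for its law when $V_0=u$, and $\PP$ when $V_0$ is uniform on $\mathcal D$ and independent of the environment.
The objects of interest are the displacement $\|X_t\|$, measured in the supremum norm, and the \emph{transmission probability}
\[T(R)=\PP_{e_1}\left(\text{the first coordinate of $X$ reaches $R$ before it reaches $-1$}\right).\]

\medskip

The mirror model goes back to Ruijgrok and Cohen \cite{RC}; see also \cite[Section 13.3]{Grimmett}.
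One expects at most diffusive transport, namely $T(R)=O(1/R)$ and $\EE\|X_t\|^2=O(t)$, up to logarithmic factors when $d=2$; see \cite{CL,NSSO} for numerical and field-theoretic evidence.
Little of this is proved.
For $d=2$ and $p=1$, the rays follow the interfaces of critical percolation, and they are all periodic \cite{BT,Grimmett}.
Kozma and Sidoravicius \cite{KS} proved a lower bound of order $1/R$ on the probability that a planar ray reaches distance $R$.
Quas \cite{Quas} established ergodic properties of infinite rays, by arguments which give no rate.
For $d\geq4$ and small $p$, Elboim, Gloria and Hern\'andez \cite{EGH} proved diffusive behavior on time scales polynomial in $1/p$.
To our knowledge, whether the trivial bound $\|X_t\|\leq t$ can be improved by a power of $t$ as $t\to\infty$ was open for $d\geq3$, and for $d=2$ with $p<1$.
We answer this question in all dimensions and at all densities.

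\begin{theorem}[Rays are polynomially sub-ballistic]\label{thm:main}
There exist $a\in(0,1/2)$ and $C<\infty$, depending only on $d$, such that for every law $\mu$ as above and all integers $R,t\geq1$,
\[T(R)\leq C\cdot(pR)^{-a}\qquad\text{and}\qquad\EE\left[\max_{s\leq t}\|X_s\|^2\right]\leq C\cdot t^2\cdot(pt)^{-a}.\]
\end{theorem}

Lengths and times enter in units of the mean free path $1/p$, and the diffusive prediction corresponds to $a=1$.
Our exponent is effective, but very small.

\begin{corollary}[Infinite rays are fractal]\label{cor:dim}
Almost surely, the set $\Gamma$ of vertices visited by any unbounded ray, started from any vertex with any velocity, satisfies
\[\liminf_{R\to\infty}\frac{\log\#\left(\Gamma\cap[-R,R]^d\right)}{\log R}\geq1+a>1.\]
\end{corollary}

We take the heuristic of ruling out straightness at every scale from the work of Basdevant, Blanc, Curien and Singh \cite{BBCS} on the frontier of Poissonian coloring, which itself builds on Aizenman and Burchard \cite{AB}.
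There, an event of uniformly positive probability obstructs the frontier at each scale.
This yields a power law, and it prevents the frontier from being straight, which raises its dimension.
In \cite{BBCS} the obstructions are carried by disjoint annuli.
Here we use the unexplored half-space in front of one ray.
The proof has two steps.

\begin{itemize}
\item \textsc{No straight scale}\textbf{.}
We look at transmission through slabs normal to the axes and to the diagonals.
Suppose that none of these probabilities decreases appreciably between the scales $L$ and $KL$.
Then, with high probability, a ray which advances in one of these directions regenerates and does not come back (Lemma \ref{lem:key}).
But reflecting the ray after a regeneration costs only a constant factor, and produces a ray which does come back.
Hence a constant factor is lost at every scale (Proposition \ref{prop:scale}).
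\item \textsc{From transmission to displacement}\textbf{.}
The dynamics preserves a natural measure, so a ray can move quickly only if slabs transmit a large flux.
This converts the first step into Theorem \ref{thm:main} and Corollary \ref{cor:dim}.
\end{itemize}

Decomposing a path at its regeneration levels is classical; see Kesten \cite{Kesten} for self-avoiding walk, and Sznitman and Zerner \cite{SZ} for random walk in random environment.
Ruling out ballistic behavior by turning a path at such points is an idea of Duminil-Copin and Hammond \cite{DCH}, made quantitative in \cite{APPP}.
Our bound on $T(R)$ is an analogue of the polynomial decay of bridges on the hexagonal lattice, obtained by Krachun and Panagiotis \cite{KP} with the parafermionic observable.

\medskip

\textbf{A related model.}
The proof does not use that rays can be retraced, which is why general scatterers are allowed.
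For instance, it covers the planar rotator model \cite{GO}, in which each vertex turns every incoming particle to the left with probability $p/2$, turns every incoming particle to the right with probability $p/2$, and is empty otherwise.

\medskip

\textbf{What remains open.}
Theorem \ref{thm:main} does not decide whether unbounded rays exist, and it falls well short of the diffusive prediction.

\begin{open}[Sharp exponent]
Do we have $T(R)\leq R^{-1+o(1)}$ for all $d\geq2$ and $p>0$?
\end{open}

We rely on the fact that a ray entering a new half-space is not influenced by what it has already seen, until it leaves that half-space.
This fails in the continuum, where a scatterer which has been touched may protrude in front of the particle.

\begin{open}[Continuum]
Is the Lorentz gas with Poissonian spherical scatterers polynomially sub-ballistic at every fixed density?
\end{open}

\section{Regeneration levels and loss of transmission at each scale}

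In this section, we show that slabs cannot remain transparent over a long range of scales.
The key lemma (Lemma \ref{lem:key}) says that a nearly constant transmission probability forces regenerations.
We then combine it with a reflection.

\subsection{Key lemma}

We begin with some notation.
Intervals of levels and of times are intervals of integers.

\medskip

\textbf{Normals and levels.}
Let
\[\mathcal N=\{\pm e_i:1\leq i\leq d\}\cup\{\pm e_i\pm e_j:1\leq i<j\leq d\}\]
be the set of axis and diagonal \emph{normals}.
For $n\in\mathcal N$, the \emph{level} $n\cdot X_t$ changes by at most $1$ at each step, and $|n\cdot x|\leq2\|x\|$ for all $x$.
Let $\tau^n_h=\inf\{t\geq0:n\cdot X_t=h\}$, with $\inf\emptyset=\infty$.
For $u\in\mathcal D$ such that $n\cdot u=1$, and for $\ell\geq0$ and $L\geq1$, set
\[T_n(\ell)=\PP_u\left(\tau^n_\ell<\tau^n_{-1}\right)\qquad\text{and}\qquad\Tb_n(L)=\frac1L\sum_{\ell=0}^{L-1}T_n(\ell).\]
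By symmetry, $T_n$ does not depend on $u$, and it depends on $n$ only through its type.
It equals $T$ for an axis normal, and we call it $S$ for a diagonal normal.
Both $T_n$ and $\Tb_n$ are non-increasing, and $T_n\leq\Tb_n\leq1$.
They are positive, since the ray may follow a staircase for any given number of steps.

\begin{lemma}\label{lem:fresh}
Fix $n\in\mathcal N$ and $j\geq1$, and write $\tau=\tau^n_j$.
On $\{\tau<\infty\}$ we have $n\cdot V_\tau=1$.
Under $\PP$ or any $\PP_u$, conditionally on $\tau<\infty$ and on $(X_t,V_t)_{t\leq\tau}$, the path $(X_{\tau+t}-X_\tau)_{t\geq0}$ stopped at level $-1$ has the law of $X$ under $\PP_{V_\tau}$, stopped at level $-1$.
\end{lemma}

\begin{proof}
The ray up to time $\tau$ is determined by $V_0$ and by the scatterers in $\{x:n\cdot x<j\}$.
From time $\tau$ until its next visit to level $j-1$, it only uses scatterers in $\{x:n\cdot x\geq j\}$.
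The claim follows from independence and translation invariance.
\end{proof}

\begin{definition}
Let $n\in\mathcal N$ and $1\leq j\leq M$.
We say that $j$ is an \emph{$(n,M)$-regeneration level} if $\tau^n_M<\infty$ and $n\cdot X_t\geq j$ for all $t\in[\tau^n_j,\tau^n_M]$.
\end{definition}

Given $n\in\mathcal N$ and $1\leq h\leq j$, consider the event
\[I^n_{h,j}=\left\{\tau^n_j<\infty,\text{ and for every $i\in[h,j)$, the ray visits level $i-1$ during $[\tau^n_i,\tau^n_j]$}\right\},\]
which is determined by the ray up to time $\tau^n_j$.
If $j$ is an $(n,M)$-regeneration level, then a level $i<j$ is one as well if and only if the ray avoids level $i-1$ during $[\tau^n_i,\tau^n_j]$.
Consequently, for $h\leq j\leq M$,
\begin{multline}\label{eq:first}
\{\text{$j$ is the smallest $(n,M)$-regeneration level in $[h,M]$}\}\\
=I^n_{h,j}\cap\{\text{after time $\tau^n_j$, the ray reaches level $M$ before level $j-1$}\}.
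\end{multline}
By Lemma \ref{lem:fresh}, this event has probability $\PP(I^n_{h,j})\cdot T_n(M-j)$.

\begin{lemma}\label{lem:key}
Let $n\in\mathcal N$, let $h,L\geq1$, and let $M\geq h+L$.
Denote by $B(n,h)$ the event that $\tau^n_{h+L}<\infty$, and yet $[h,h+L)$ contains no $(n,M)$-regeneration level.
Then
\[\PP(B(n,h))\leq\left(\frac{\Tb_n(L)}{T_n(M)}-1\right)\cdot\PP(\tau^n_M<\infty).\]
\end{lemma}

\begin{proof}
Write $f_j=\PP(I^n_{h,j})$, and fix $k\in[h,h+L)$.
When $\tau^n_k<\infty$, the level $k$ is an $(n,k)$-regeneration level.
Applying \eqref{eq:first} with $k$ in place of $M$, and then with $M$, we get
\begin{align*}
\PP(\tau^n_k<\infty)&=\sum_{j=h}^kf_j\,T_n(k-j),\\
\PP(\text{$[h,k]$ contains an $(n,M)$-regeneration level})&=\sum_{j=h}^kf_j\,T_n(M-j).
\end{align*}
The second event is included in the first, and $B(n,h)$ is included in their difference.
Since $T_n(M-j)\geq T_n(M)$, it follows that
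\[\PP(B(n,h))\leq\sum_{j=h}^kf_j\cdot\big(T_n(k-j)-T_n(M)\big).\]
We now average over the $L$ values of $k$.
As $T_n(\ell)-T_n(M)\geq0$ for all $\ell<L$, this gives
\[\PP(B(n,h))\leq\big(\Tb_n(L)-T_n(M)\big)\cdot\sum_{j=h}^{h+L-1}f_j.\]
Finally, we have
\[T_n(M)\cdot\sum_{j=h}^{h+L-1}f_j\leq\sum_{j=h}^{h+L-1}f_j\,T_n(M-j)\leq\PP(\tau^n_M<\infty),\]
and the lemma follows.
\end{proof}

\subsection{Reflecting the ray}

Let $\mathcal P$ be the set of ordered pairs $(n,m)\in\mathcal N^2$ such that $n\cdot m=0$.
For such a pair, the reflection in the hyperplane $m^\perp$ is a symmetry of the lattice which fixes $n$ and reverses $m$.
Given integers $\ell,b,\rho\geq1$ with $\ell>2\rho$, set
\[E^n_\ell(m,b,\rho)=\left\{\tau^n_\ell<\tau^n_{-1}\right\}\cap\left\{\text{$X$ reaches $\{x:m\cdot x\geq b\}$ before leaving $[-\rho,\rho]^d$}\right\}.\]
Since $\ell>2\rho$, the ray has left the box by time $\tau^n_\ell$.
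Hence this event is determined by the path stopped at time $\tau^n_{-1}$, and Lemma \ref{lem:fresh} applies to it.

The reflection may change the incoming velocity.
The next lemma repairs this at a cost which does not depend on $p$.

\begin{lemma}\label{lem:flip}
Let $(n,m)\in\mathcal P$, and let $u\in\mathcal D$ be such that $n\cdot u=1$.
If $L\geq1/p$ is an integer, $b>L$ and $\ell>2(\rho+L)$, then
\[\PP_u\big(E^n_\ell(m,b,\rho)\big)\leq4d\cdot\PP_u\big(E^n_\ell(-m,b-L,\rho+L)\big).\]
\end{lemma}

\begin{proof}
Let $u'$ be the reflection of $u$ in $m^\perp$.
By symmetry,
\[\PP_u\big(E^n_\ell(m,b,\rho)\big)=\PP_{u'}\big(E^n_\ell(-m,b,\rho)\big).\]
If $u'=u$, we are done.
Otherwise $u'$ is orthogonal to $u$, because $n\cdot u'=n\cdot u=1$.
For $k\in[0,L)$, the event that the first $k$ steps equal $u$ and the next one equals $u'$ has $\PP_u$-probability $(1-p)^k\cdot p/(2d-2)$.
These events are disjoint, and their total probability is
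\[\frac{1-(1-p)^L}{2d-2}\geq\frac{1-e^{-1}}{2d-2}\geq\frac1{4d}.\]
On the $k$-th event, we have $\tau^n_{k+1}=k+1$ and $V_{k+1}=u'$.
By Lemma \ref{lem:fresh}, the path $(X_{k+1+t}-X_{k+1})_{t\geq0}$ then realizes $E^n_\ell(-m,b,\rho)$ with probability $\PP_{u'}(E^n_\ell(-m,b,\rho))$.
When it does, the whole ray realizes $E^n_\ell(-m,b-L,\rho+L)$.
Indeed, the first $k+1\leq L$ steps increase the level $n\cdot X$, and they change $m\cdot X$ and each coordinate by at most $L$.
\end{proof}

\subsection{A constant factor is lost at each scale}

\begin{proposition}\label{prop:scale}
There exist an integer $K\geq10$ and a constant $\delta_0>0$, depending only on $d$, such that for every integer $L\geq1/p$,
\[\max_{n\in\mathcal N}\frac{\Tb_n(L)}{T_n(KL)}\geq1+\delta_0.\]
\end{proposition}

\begin{proof}
Set $J=2\cdot\#\mathcal P+1$, and define
\[r_i=4\cdot10^i\cdot L\quad\text{for $i\in[1,J]$},\qquad M=10\,r_J=:KL,\qquad\delta=\max_{n\in\mathcal N}\frac{\Tb_n(L)}{T_n(M)}-1.\]
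Let $\sigma_i=\inf\{t\geq0:\|X_t\|=r_i\}$, and let $G=\{\sigma_J<\infty\}$.
We have $\PP(G)>0$.
With the notation of Lemma \ref{lem:key} for these values of $L$ and $M$, consider the bad event
\[B=\bigcup_{n\in\mathcal N}\ \bigcup_{i=1}^JB(n,r_i/4).\]
Since $\{\tau^n_M<\infty\}\subset G$ for every $n$, that lemma yields
\begin{equation}\label{eq:bad}
\PP(B)\leq\#\mathcal N\cdot J\cdot\delta\cdot\PP(G).
\end{equation}
We will bound $\PP(G\setminus B)$ by a constant times $\PP(B)$, by reflecting the rays of $G\setminus B$ into $B$.

\medskip

\textsc{Choice of a plane of reflection}\textbf{.}
For every $z\in\Z^d$, there exists $(n,m)\in\mathcal P$ such that $n\cdot z\geq\|z\|/2$ and $m\cdot z\geq\|z\|/2$.
Indeed, by symmetry we may assume that $z_1=\|z\|$ and $z_2\geq0$.
We then take $(e_1,e_2)$ if $z_2\geq z_1/2$, and $(e_1+e_2,e_1-e_2)$ otherwise.
Apply this to the points $X_{\sigma_1},\ldots,X_{\sigma_J}$.
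By the pigeonhole principle, on $G$ the same pair is suitable for three of them.
Thus $G$ is the union, over $(n,m)\in\mathcal P$ and $i\in[1,J]$, of the events $G(n,m,i)$ that $\sigma_J<\infty$ and that, for some indices $i_-<i<i_+$ in $[1,J]$,
\begin{equation}\label{eq:three}
n\cdot X_{\sigma_k}\geq r_k/2\quad\text{and}\quad m\cdot X_{\sigma_k}\geq r_k/2\qquad\text{for all $k\in\{i_-,i,i_+\}$}.
\end{equation}

Fix $(n,m,i)$, and write $r=r_i$ and $h=r/4$.
For $j\in[h,h+L)$, define
\[A_j=I^n_{h,j}\cap\Big\{\max_{t\leq\tau^n_j}\|X_t\|\leq r\Big\}\cap\Big\{\max_{t\leq\tau^n_j}m\cdot X_t\geq r_1/2\Big\},\]
which is determined by the ray up to time $\tau^n_j$.
On $A_j$, let $Y^j_t=X_{\tau^n_j+t}-X_{\tau^n_j}$, and set
\begin{align*}
F^+_j&=A_j\cap\left\{\text{$Y^j$ realizes $E^n_{M-j}(m,\,3r,\,2r_J)$}\right\},\\
F^-_j&=A_j\cap\left\{\text{$Y^j$ realizes $E^n_{M-j}(-m,\,3r-L,\,2r_J+L)$}\right\}.
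\end{align*}
We have $M-j\geq9r_J>2(2r_J+L)$, so Lemmas \ref{lem:fresh} and \ref{lem:flip} give
\begin{equation}\label{eq:compare}
\PP(F^+_j)\leq4d\cdot\PP(F^-_j).
\end{equation}

\medskip

\textsc{The event $G(n,m,i)\setminus B$ is covered by the $F_j^+$}\textbf{.}
Suppose that $G(n,m,i)$ occurs and that $B$ does not.
By \eqref{eq:three}, we have $n\cdot X_{\sigma_i}\geq r/2\geq h+L$.
As $B(n,h)$ fails, there is an $(n,M)$-regeneration level in $[h,h+L)$, and we let $j$ be the smallest.
By \eqref{eq:first}, the event $I^n_{h,j}$ occurs, and $Y^j$ reaches $n$-level $M-j$ before $n$-level $-1$.

Up to time $\sigma_{i_-}$, we have $n\cdot X_t\leq2r_{i_-}\leq r/5<j$.
Therefore $\sigma_{i_-}<\tau^n_j<\sigma_i$.
Since $m\cdot X_{\sigma_{i_-}}\geq r_1/2$, the event $A_j$ occurs.
Moreover, at time $t=\sigma_{i_+}-\tau^n_j$, we have
\[m\cdot Y^j_t\geq r_{i_+}/2-2r\geq3r,\]
and $\|Y^j\|\leq r_{i_+}+r\leq2r_J$ up to that time.
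Hence $F^+_j$ occurs.

\medskip

\textsc{The $F_j^-$ are disjoint and included in $B$}\textbf{.}
On $F^-_j$, the level $j$ is the smallest $(n,M)$-regeneration level in $[h,M]$, by \eqref{eq:first}.
So these events are disjoint.

Next, suppose that $F^-_j$ occurs.
By time $\tau^n_j$, the quantity $m\cdot X$ has reached $r_1/2\geq r_1/4+L$.
At some later time $t$, we have
\[m\cdot X_t\leq2r-(3r-L)<0.\]
Up to time $t$, we have $\|X\|\leq r+2r_J+L\leq4r_J$, and thus $m\cdot X\leq8r_J<M$.
In words, the ray crosses all the $m$-levels of $[r_1/4,r_1/4+L)$, and then falls below all of them before time $\tau^m_M$.
None of them is an $(m,M)$-regeneration level, so $B(m,r_1/4)$ occurs.

\medskip

\textsc{Conclusion}\textbf{.}
The last two steps and \eqref{eq:compare} give
\[\PP\big(G(n,m,i)\setminus B\big)\leq\sum_j\PP(F^+_j)\leq4d\sum_j\PP(F^-_j)\leq4d\cdot\PP(B).\]
Summing over $(n,m,i)$ and using \eqref{eq:bad}, we obtain
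\[\PP(G)\leq(1+4d\cdot\#\mathcal P\cdot J)\cdot\PP(B)\leq(1+4d\cdot\#\mathcal P\cdot J)\cdot\#\mathcal N\cdot J\cdot\delta\cdot\PP(G).\]
As $\PP(G)>0$, this bounds $\delta$ from below by a positive constant which depends only on $d$.
\end{proof}

Iterating over the scales yields a power law.

\begin{corollary}\label{cor:product}
There exists $a\in(0,1/2)$, depending only on $d$, such that for every integer $R\geq1$,
\[T(R)\cdot S(R)\leq2\cdot(pR/2)^{-2a}.\]
\end{corollary}

\begin{proof}
Let $\Pi(L)=\Tb_{e_1}(L)\cdot\Tb_{e_1+e_2}(L)$, and let $\eta=\delta_0/(2+2\delta_0)<1/2$.
Fix an integer $L\geq1/p$, and take a normal $n$ which attains the maximum in Proposition \ref{prop:scale}.
By monotonicity,
\[\Tb_n(2KL)\leq\frac{\Tb_n(KL)+T_n(KL)}2\leq\frac12\left(1+\frac1{1+\delta_0}\right)\cdot\Tb_n(L)=(1-\eta)\cdot\Tb_n(L).\]
The average associated with the other type of normal does not increase, so $\Pi(2KL)\leq(1-\eta)\cdot\Pi(L)$.
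Define $a\in(0,1/2)$ by $(2K)^{-2a}=1-\eta$, and set $L_0=\lceil1/p\rceil\leq2/p$.
Then $\Pi((2K)^kL_0)\leq(1-\eta)^k$ for all $k\geq0$.
Since $\Pi$ is non-increasing and at most $1$, we get $\Pi(R)\leq2\cdot(R/L_0)^{-2a}$ for all $R\geq1$.
It remains to note that $T(R)\,S(R)\leq\Pi(R)$.
\end{proof}

\section{Displacement and dimension bounds}

In this section, we deduce Theorem \ref{thm:main} and Corollary \ref{cor:dim} from Corollary \ref{cor:product}.
This is where we use that scatterers are bijections.
We first compare $T$ with $S$, and then we relate $T$ to the displacement.

\subsection{Counting departures}

Consider the map
\[\big((\pi_x)_x,u\big)\longmapsto\big((\pi_{x+v})_x,v\big),\qquad\text{where $v=\pi_0(u)$},\]
which performs one step and recenters the environment at the particle.
It is invertible.
It also preserves $\PP$: for each $v$ and each environment, exactly one $u$ satisfies $\pi_0(u)=v$, and the law of the environment is translation invariant.
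Thus, the ray extends to negative times, and $(V_t)_{t\in\Z}$ is stationary under $\PP$.

Call $t\in\Z$ an \emph{$(n,R)$-departure} if $n\cdot V_t=1$ and if, after time $t$, the ray reaches level $n\cdot X_t+R$ before level $n\cdot X_t-1$.
By stationarity, for every $t$,
\begin{equation}\label{eq:dep}
\PP(\text{$t$ is an $(n,R)$-departure})=\begin{cases}T(R)/(2d)&\text{if $n$ is an axis normal,}\\S(R)/d&\text{if $n$ is a diagonal normal.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:many}
Let $R\geq1$.
If $s<s'$ and $n\cdot(X_{s'}-X_s)\geq2R$, then $(s,s']$ contains at least $R$ times which are $(n,R)$-departures.
\end{lemma}

\begin{proof}
Measure levels relative to $n\cdot X_s$, and let $s''\leq s'$ be the first visit to level $2R$ after time $s$.
For each $k\in[1,R]$, consider the time which immediately follows the last visit to level $k-1$ during $[s,s'']$.
At that time the ray steps up to level $k$, and it then reaches level $k+R\leq2R$ without returning to level $k-1$.
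These $R$ times are distinct.
\end{proof}

\begin{proposition}\label{prop:TS}
For every $R\geq1$, we have $T(2R)\leq12\cdot S(R)$.
\end{proposition}

\begin{proof}
If $t$ is an $(e_1,2R)$-departure, let $t^+$ be the first later time at which $e_1\cdot X$ has increased by $2R$.
Say that such a time $t$ is \emph{linked} to $s$ when $s\in(t,t^+]$ and $s$ is an $(n,R)$-departure for one of the two normals $n=e_1\pm e_2$.

For one of these two normals, we have $n\cdot(X_{t^+}-X_t)\geq2R$.
By Lemma \ref{lem:many}, every $(e_1,2R)$-departure is therefore linked to at least $R$ times.

Conversely, suppose that $t_1<t_2$ are both linked to $s$.
Then $t_2-1\in[t_1,t_1^+]$, so
\[e_1\cdot X_{t_2}=e_1\cdot X_{t_2-1}+1>e_1\cdot X_{t_1}.\]
The times linked to $s$ thus have distinct $e_1$-levels, all of which lie in $[e_1\cdot X_s-2R,\,e_1\cdot X_s]$.
Hence there are at most $2R+1$ of them.

By stationarity,
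\[\sum_{k\geq1}\PP(\text{$0$ is linked to $k$})=\sum_{k\geq1}\PP(\text{$-k$ is linked to $0$}).\]
With \eqref{eq:dep}, this gives $R\cdot T(2R)/(2d)\leq(2R+1)\cdot2S(R)/d$, and the result follows.
\end{proof}

\begin{proposition}\label{prop:tail}
For all integers $R,t\geq1$, we have
\[\PP\left(\max_{s\leq t}\|X_s\|\geq2R\right)\leq\frac{t\cdot T(R)}R.\]
\end{proposition}

\begin{proof}
On this event, Lemma \ref{lem:many} provides an axis normal $n$ for which $[1,t]$ contains at least $R$ times that are $(n,R)$-departures.
By \eqref{eq:dep}, the expected number of departures in $[1,t]$, summed over the $2d$ axis normals, is $t\cdot T(R)$.
We conclude by Markov's inequality.
\end{proof}

\subsection{Proofs of the main results}

Below, the constants $C_1,C_2,C_3$ depend only on $d$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By monotonicity, Proposition \ref{prop:TS} and Corollary \ref{cor:product},
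\[T(2R)^2\leq12\cdot T(R)\cdot S(R)\leq24\cdot(pR/2)^{-2a}.\]
Since $T$ is non-increasing and at most $1$, we deduce that $T(R)\leq C_1\cdot(pR)^{-a}$ for every $R\geq1$.
This is the first assertion.

Now set $M_t=\max_{s\leq t}\|X_s\|$.
For real $x\geq2$, Proposition \ref{prop:tail} with $R=\lfloor x/2\rfloor\geq x/4$ gives
\begin{equation}\label{eq:tail}
\PP(M_t\geq x)\leq C_2\cdot t\cdot p^{-a}\cdot x^{-1-a}.
\end{equation}
Taking $C_2\geq4$, the same bound holds for $x\in(0,2)$, where the right-hand side exceeds $1$.
As $M_t\leq t$ and $a<1/2$, we obtain
\[\EE\left[M_t^2\right]=\int_0^t2x\cdot\PP(M_t\geq x)\,\mathrm dx\leq2C_2\cdot t\cdot p^{-a}\int_0^tx^{-a}\,\mathrm dx\leq C_3\cdot t^2\cdot(pt)^{-a}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
There are countably many initial positions and velocities, and the lower limit in the statement is unchanged when $\Gamma$ is translated.
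So it suffices to treat the ray under $\PP$.

Set $t_k=\lceil2^{k(1+a)}/k^2\rceil$.
By \eqref{eq:tail}, the probabilities $\PP(M_{t_k}\geq2^k)$ are summable.
By the Borel--Cantelli lemma, almost surely, for all large $k$ the ray stays in $[-2^k,2^k]^d$ up to time $t_k$.
If the ray is unbounded, then the pairs $(X_t,V_t)$ are all distinct, since a repetition would make it periodic.
Each vertex is then visited at most $2d$ times, and so
\[\#\left(\Gamma\cap[-2^k,2^k]^d\right)\geq\frac{2^{k(1+a)}}{2d\cdot k^2}\qquad\text{for all large $k$}.\]
The claim follows by monotonicity in the size of the box.
\end{proof}

\end{document}
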